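\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[parfill]{parskip}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\CW}{\mathbb{C}[W]}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\bIC}{\mathbf{IC}}
\newcommand{\WF}{\mathrm{WF}}
\newcommand{\Sing}{\mathrm{SS}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\sgn}{\mathrm{sgn}}

\begin{document}

\title[Special modules and wave front sets]
{Special modules and wave front sets\\ of modular perverse sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the wave front set of a simple perverse sheaf on a flag variety,
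with coefficients in a field of characteristic $\ell$, is the closure of a single
nilpotent orbit, and that the orbits which occur are exactly the $\ell$-special
ones. For the positive basis of the group algebra of the Weyl group given by
modular tilting sheaves, we determine all two-sided cells, families and special
modules. The results hold in all types and for all primes, including the bad ones.
\end{abstract}

\maketitle

\section{Introduction and description of the results}\label{s1}

In \cite{KM}, Kildetoft and Mazorchuk attached a {\em special} simple module to
each idempotent two-sided cell of an algebra with a positive basis. For the
Kazhdan-Lusztig basis of a Weyl group $W$ one gets Lusztig's special
representations, and these have a geometric meaning. Let $\cB$ be the flag variety
of a simple complex group $G$ with Weyl group $W$, and let $\mu:T^*\cB\to\cN$ be
the moment map onto the nilpotent cone. The {\em wave front set} of a constructible
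complex $F$ on $\cB$ with singular support $\Sing(F)$ is
\begin{displaymath}
\WF(F):=\overline{G\cdot\mu(\Sing(F))}\subset\cN .
\end{displaymath}
With complex coefficients, the wave front set of the intersection cohomology complex
of a Schubert variety is the closure of one orbit. The orbits which occur are the
special ones, they index the two-sided cells, and their Springer representations are
the special modules, see \cite{BB,Jo,BV1,BV2}. This theory rests on primitive
ideals in enveloping algebras.

The present paper establishes the corresponding theory for coefficients in a field
of characteristic $\ell>0$. Here no enveloping algebra is available, and the stalks
of intersection cohomology complexes are not known in general, even in type $A$,
see \cite{Wi}. One still has a positive basis of $\CW$, formed by the characters of
indecomposable tilting perverse sheaves. Following \cite{Ch}, call a nilpotent orbit
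{\em $\ell$-special} if its Springer representation is obtained, by truncated induction,
from a special representation of the Weyl group of the centralizer of an
$\ell$-element in the dual group. We prove the following, for every $G$ and every $\ell$.
\begin{itemize}
\item The wave front set of any simple perverse sheaf on $\cB$ is the closure of
one orbit. No equivariance is assumed. The orbits which occur are exactly the
$\ell$-special ones (Theorems~\ref{thmwf} and~\ref{thmclass}).
\item The two-sided cells of the tilting basis are in bijection with the
$\ell$-special orbits. The special module of a cell is the Springer representation
of its orbit (Theorems~\ref{thmcell} and~\ref{thmclass}).
\item A closed formula gives the cell to which each simple $W$-module belongs
(Theorem~\ref{thmfam}). It determines the wave front sets of all modular intersection
cohomology complexes of Schubert varieties, without any knowledge of their stalks
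(Corollary~\ref{corlead}).
\end{itemize}
For example, in type $E_8$ the $46$ Kazhdan-Lusztig two-sided cells are replaced
by $64$, $50$ and $47$ cells for $\ell=2$, $3$ and $5$, respectively.

The closest earlier work concerns the $\ell$-canonical basis. Jensen determined
its cells in type $A$, obtained partial results in types $B$ and $C$, and applied
\cite{KM} to define its special modules and families, see \cite{Je1,Je2}. Miemietz,
Roth and Tubbenhauer \cite{MRT} described how the subregular and the submaximal cell
decompose. For good $\ell$, the tilting basis is the $\ell$-canonical basis of the
dual group at $v=1$, see \cite{AR}. For bad $\ell$, which is our main concern, it is
governed instead by the multiplicative Soergel modules of \cite{BR}, and we make no
claim about the $\ell$-canonical basis in that case.

Our proof has two steps. Positivity of characteristic cycles, combined with the
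Perron-Frobenius Theorem, attaches an orbit to each cell. This orbit is then bounded
from below using elements of $G$ of order prime to $\ell$, and from above using
elements of the dual group of order a power of $\ell$. Two theorems on character
sheaves, due to Lusztig \cite{Lu4} and to Geck and H\'ezard \cite{GH}, show that the
bounds meet. Characteristic cycles were applied to modular perverse sheaves in \cite{VW}.
The roles of the two kinds of elements are suggested by the work \cite{BDT,Ch} on
Brauer characters of finite reductive groups, whose results we do not use.

The paper is organized as follows. Section~\ref{s2} introduces the tilting basis.
Section~\ref{s3} collects the facts on characteristic cycles that we need.
In Section~\ref{s4} we relate special modules to wave front sets.
Section~\ref{s5} contains the two bounds and Section~\ref{s6} the classification.
In Section~\ref{s7} we make the answer explicit in the classical and in the
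exceptional types.

\section{The tilting basis: definition and basic properties}\label{s2}

\subsection{Setup}\label{s2.1}

Let $G$ be a simple complex algebraic group of adjoint type, $T\subset B$ a maximal
torus and a Borel subgroup, and $\cB=G/B$. We write $|w|$ for the length of $w\in W$
and $w_0$ for the longest element. We identify the Lie algebra of $G$ with its dual,
and nilpotent orbits with unipotent classes. For an orbit $\OO$, set
$d(\OO):=\frac12(\dim\cN-\dim\OO)$. We write $\OO\leq\OO'$ if $\OO\subset\overline{\OO'}$.

Fix a prime $\ell$ and a field $\Bbbk$ of characteristic $\ell$. Unless stated
otherwise, sheaves are sheaves of $\Bbbk$-vector spaces in the classical topology,
complexes are bounded and algebraically constructible, and functors are derived.
An {\em $\ell$-element} is an element whose order is a power of $\ell$, and an
{\em $\ell'$-element} is one of finite order prime to $\ell$. The number $1$ counts
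as a power of every prime.

For $g\in T$, let $G_g$ be the connected centralizer of $g$ and $W_g$ its Weyl
group. For $s\in T^\vee:=\mathrm{Hom}(X_*(T),\mathbb{C}^\times)$, let $W(s)$ be the
subgroup of $W$ generated by the reflections in all roots $\alpha$ with $s(\alpha^\vee)=1$.

For a simple module $E$ over a Weyl group, $\mathbf{a}(E)$ and $\mathbf{b}(E)$ are
the invariants of \cite[Chapter~4]{Lu1}. Thus $\mathbf{b}(E)$ is the least degree of a
symmetric power of the reflection representation which contains $E$. We have
$\mathbf{a}(E)\leq\mathbf{b}(E)$, with equality if and only if $E$ is special in the
sense of Lusztig. Directly from the definition,
\begin{equation}\label{eqb}
\mathbf{b}(E')\leq\mathbf{b}(E)\quad\text{for every constituent $E'$ of $E|_{W(s)}$}.
\end{equation}
If $E'\in\Irr(W(s))$ is special, then its {\em truncated induction} $j(E')$ is the
unique constituent of the induced module with the same $\mathbf{b}$-invariant.

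\subsection{Tilting sheaves}\label{s2.2}

For a complex $F$ on $\cB$ which is constructible along Schubert cells, let $\chi_w(F)$
be the Euler characteristic of its stalk on $BwB/B$, and set
\begin{displaymath}
[F]:=\sum_{w\in W}(-1)^{|w|}\chi_w(F)\,w\in\mathbb{Z}[W].
\end{displaymath}
The perverse sheaves of this kind form a highest weight category. Let $\IC_w$,
$\mathcal{T}_w$ and $\mathcal{P}_w$ be its simple, indecomposable tilting and
indecomposable projective objects. The standard object indexed by $w$ has class $w$,
so $[\IC_w]$ is $w$ plus lower terms for the Bruhat order. All these classes depend
only on $\ell$, not on $\Bbbk$. Set
\begin{displaymath}
t_x:=[\mathcal{T}_x]\qquad\text{and}\qquad L_x:=\IC_{xw_0}.
\end{displaymath}
Let $\langle\ ,\ \rangle$ be the bilinear form on $\CW$ for which $W$ is orthonormal,
and let $c\mapsto c^*$ be the linear extension of $w\mapsto w^{-1}$. The following is known.

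\begin{proposition}\label{proptilt}
The $t_x$ form a basis of $\CW$ with non-negative structure constants, and $t_e=1$.
Moreover, $\langle t_xw_0,[L_y]\rangle=\delta_{x,y}$.
\end{proposition}

\begin{proof}
Tilting sheaves have free-monodromic lifts. These lifts are closed under convolution,
and convolution induces the multiplication of $\mathbb{Z}[W]$. This holds over any field,
see \cite[Sections~5--7]{BR}, and gives the first claim. Ringel duality gives
$[\mathcal{P}_{xw_0}]=t_xw_0$, see \cite{BBM,AR}. The second claim is therefore BGG reciprocity.
\end{proof}

\subsection{Cells, special modules and families}\label{s2.3}

We apply \cite{KM} to the basis $\{t_x\}$. We write $x\leq_L y$ if $t_y$ appears in
$t_zt_x$ for some $z$, and define $\leq_J$ similarly using multiplication on both
sides. The equivalence classes are the {\em left} and the {\em two-sided cells}.

The element $t:=\sum_x t_x$ acts on the cell module $C_\cL$ of a left cell $\cL$ by a
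positive matrix. Its Perron-Frobenius eigenvalue occurs on a unique simple subquotient,
the {\em special module}. This module depends only on the two-sided cell $\cJ$ containing
$\cL$, see \cite[Corollary~3 and Theorem~6]{KM}. As $\CW$ is semi-simple,
\cite[Proposition~13]{KM} gives two more facts. The dimension of the special module is
the number of left cells in $\cJ$. Further, $\cJ$ is {\em idempotent}, that is, $t_z$
appears in $t_xt_y$ for some $x,y,z\in\cJ$.

\begin{lemma}\label{lemdual}
\begin{enumerate}[$($i$)$]
\item\label{lemdual.1} The coefficient of $[L_y]$ in $t_x^*[L_z]$ equals the
coefficient of $t_z$ in $t_xt_y$.
\item\label{lemdual.2} For $\Sigma\subset W$, the span of all $[L_x]$ with
$x\in\Sigma$ is a two-sided ideal if and only if $\Sigma$ is a lower set for $\leq_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim~\eqref{lemdual.1} is the equality
$\langle t_yw_0,t_x^*[L_z]\rangle=\langle t_xt_yw_0,[L_z]\rangle$.
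The orthogonal complement of the span in~\eqref{lemdual.2} is $Vw_0$, where $V$ is
spanned by all $t_x$ with $x\notin\Sigma$. It is a two-sided ideal if and only if
$V$ is one.
\end{proof}

For a two-sided cell $\cJ$, we thus have ideals $I_{<\cJ}\subset I_{\leq\cJ}$, spanned
by the $[L_x]$ with $x<_J\cJ$ and with $x\leq_J\cJ$, respectively. The simple constituents
of the left module $I_{\leq\cJ}/I_{<\cJ}$ form the {\em family} of $\cJ$. The bimodule
$\CW$ is the direct sum of the pairwise non-isomorphic simple blocks $\CW_E$, where
$E\in\Irr(W)$. Hence each $E$ belongs to exactly one family.

\section{Characteristic cycles and Springer representations}\label{s3}

\subsection{Singular support}\label{s3.1}

Let $Y$ be a smooth variety. For a complex $F$ on $Y$, let $\chi(F)$ be the function
given by the Euler characteristics of the stalks. We use the following facts, which hold
over any field, see \cite[Chapters~5, 6 and 8--10]{KS} and \cite{VW}.
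\begin{enumerate}[(M1)]
\item A constructible function $\tau$ has a characteristic cycle $\CC(\tau)$ in $T^*Y$.
Let $(y,\xi)$ be a general point of one of its components. Let $f$ be a holomorphic
germ with $f(y)=0$ such that the graph of $df$ meets this component transversally at
$(y,\xi)$. Then the multiplicity of the component is
$\pm\big(\tau(y)-\int_M\tau\,d\chi\big)$, where $M$ is the Milnor fibre of $f$ at $y$.
\item If $F$ is perverse, then $\CC(\chi(F))$ is effective and has support $\Sing(F)$.
The singular support of a complex is the union of those of the composition factors of its
perverse cohomology sheaves.
\item If $f(y)=0$ and $df(y)\notin\Sing(F)$, then $F_y\to R\Gamma(M,F)$ is an isomorphism.
\item Let $Y'$ be smooth and either projective or affine, $\Lambda\subset T^*Y$ closed and
conic, and $K$ a complex on $Y'\times Y$ with $\Sing(K)\subset T^*Y'\times\Lambda$. Then
the same inclusion holds for $p_1^*F'\otimes K$, for any complex $F'$ on $Y'$.
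Moreover, $\Sing(p_{2*}K)\subset\Lambda$.
\end{enumerate}
The first part of (M4) follows from \cite[Corollary~6.4.5]{KS}. For projective $Y'$, the
second part is the estimate for proper direct images. For affine $Y'$, embed $Y'$ in a
vector space and apply \cite[Theorem~1.16]{GS}.

\subsection{The Steinberg variety}\label{s3.2}

Let $Y_w\subset\cB\times\cB$ be the $G$-orbit of $(B,wB)$ and $\Lambda_w$ the closure of
its conormal bundle. The moment map $\mu_2$ of the second factor maps $\Lambda_w$ onto the
closure of a nilpotent orbit $\St(w)$. Let $\bIC_w$ be the intersection cohomology complex
of $\overline{Y_w}$. Up to shift, it restricts to $\IC_w$ on $\{B\}\times\cB$, and
$\mu_2(\Sing(\bIC_w))=\WF(\IC_w)$.

Identify $w\in W$ with $(-1)^{|w|+\dim\cB}$ times the indicator function of $Y_w$. Then
$[\IC_w]=\chi(\bIC_w)$. The map $\CC$ identifies $\CW$ with the span of the $[\Lambda_w]$,
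and $\CC(w)$ is $[\Lambda_w]$ plus lower terms. By \cite{KT}, this is the usual
identification of $\CW$ with the top homology of the Steinberg variety.

For $E\in\Irr(W)$, let $\OO_E$ be the orbit attached to $E$ by the Springer correspondence,
normalized so that $\OO_\sgn=\{0\}$. For $e\in\OO$, let $V$ be the top homology of the
Springer fibre of $e$ and $A$ the component group of the centralizer of $e$. The
{\em Springer representation} $E_\OO:=V^A$ is simple, and $\mathbf{b}(E_\OO)=d(\OO)$. The
following holds for any connected reductive group, see \cite[Chapter~3]{CG}.
\begin{enumerate}[(S1)]
\item For a closed $G$-stable $Z\subset\cN$, the elements of $\CW$ whose cycle is supported
in $\mu_2^{-1}(Z)$ form the ideal $S_Z:=\bigoplus_{\OO_E\subset Z}\CW_E$.
\item If $\OO$ is open in $Z$, then $S_Z/S_{Z\setminus\OO}\cong(V\otimes V)^A$ as bimodules.
If $\St(w)=\OO$, then $[\Lambda_w]$ corresponds to the sum of $[C]\otimes[C']$ over an
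$A$-orbit of pairs $(C,C')$ of components of the Springer fibre.
\end{enumerate}

An orbit $\OO$ is {\em $\ell$-special} if $E_\OO=j(E')$ for an $\ell$-element $s\in T^\vee$
and a special $E'\in\Irr(W(s))$.

\subsection{Positivity}\label{s3.3}

For a closed $G$-stable $Z\subset\cN$, let $I_Z$ be the span of all $[L_x]$ such that
$\WF(L_x)\subset Z$. We have $I_Z\subset S_Z$. Call an element of $\CW$ {\em effective} if it
is a combination of the $[L_x]$ with non-negative real coefficients.

\begin{lemma}\label{lempos}
\begin{enumerate}[$($i$)$]
\item\label{lempos.1} The space $I_Z$ is a two-sided ideal. In particular, $x\leq_J y$
implies $\WF(L_x)\subset\WF(L_y)$.
\item\label{lempos.2} Let $\OO$ be open in $Z$ and $c\in I_Z$ effective. If $c$ involves
some $[L_x]$ with $\OO\subset\WF(L_x)$, then $c$ does not annihilate $E_\OO$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $[L_z]\in I_Z$, then $t_x^*[L_z]$ lies in $S_Z$ and is effective by Lemma~\ref{lemdual}.
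By (M2), the cycles of its summands do not cancel, so it lies in $I_Z$. Hence $I_Z$ is a
left ideal. Swapping the factors of $\cB\times\cB$ shows that $[\IC_w]^*=[\IC_{w^{-1}}]$ and
that these two sheaves have the same wave front set. Thus $I_Z^*=I_Z$, and
claim~\eqref{lempos.1} follows, using Lemma~\ref{lemdual}\eqref{lemdual.2}.

In~\eqref{lempos.2}, the image of $c$ in $V\otimes V$ is a non-zero combination of the
$[C]\otimes[C']$ with non-negative coefficients. So is its average over $A\times A$. Hence
$c$ has a non-zero component in $V^A\otimes V^A$, which is the block of $E_\OO$.
\end{proof}

\section{Special modules and wave front sets}\label{s4}

\subsection{The orbit of a two-sided cell}\label{s4.1}

\begin{theorem}\label{thmcell}
For each two-sided cell $\cJ$, there is an orbit $\OO(\cJ)$ such that
$\WF(L_x)=\overline{\OO(\cJ)}$ for all $x\in\cJ$. The special module of $\cJ$ is
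$E_{\OO(\cJ)}$, and it belongs to the family of $\cJ$. The map $\cJ\mapsto\OO(\cJ)$ is
injective and order preserving.
\end{theorem}

\begin{proof}
By Lemma~\ref{lempos}\eqref{lempos.1}, all $L_x$ with $x\in\cJ$ have the same wave front set
$Z$, and $I_{\leq\cJ}\subset I_Z$. Let $\OO$ be any orbit which is open in $Z$, and let
$\rho:\CW\to\mathrm{End}(E_\OO)$ be the action map. By Lemma~\ref{lempos}\eqref{lempos.2},
$\rho(c)\neq0$ for every effective $c\in I_{\leq\cJ}$ which does not lie in $I_{<\cJ}$.

We first show that $\rho(I_{<\cJ})=0$. Choose $x,y,z\in\cJ$ such that $t_z$ appears in
$t_xt_y$. Then $t_x^*[L_z]$ is effective and involves $[L_y]$, so $\rho(t_x^*)\neq0$.
On the other hand, $t_x^*I_{<\cJ}=0$ by Lemma~\ref{lemdual}\eqref{lemdual.1}. The image
$\rho(I_{<\cJ})$ is an ideal of a simple algebra and is annihilated by a non-zero element.
It is therefore zero.

Let $\cL$ be a left cell which is minimal, for $\leq_L$, among the left cells in $\cJ$.
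By Lemma~\ref{lemdual}\eqref{lemdual.1}, the $[L_y]$ with $y\in\cL$ span a left submodule
$D$ of $I_{\leq\cJ}/I_{<\cJ}$, and $D$ is dual to $C_\cL$. The matrix of $t^*$ on $D$ is the
transpose of the matrix of $t$ on $C_\cL$. Let $\lambda$ be their Perron-Frobenius eigenvalue
and $v\in D$ an eigenvector of $t^*$ for $\lambda$ with positive coordinates. The map $\rho$
induces a homomorphism of left modules $D\to\mathrm{End}(E_\OO)$, and $\rho(v)\neq0$. Hence
$E_\OO$ is a constituent of $D$ on which $t^*$ has the eigenvalue $\lambda$. As all
$W$-modules are self-dual, $E_\OO$ is the special subquotient of $C_\cL$.

The special subquotient is unique and $E_\OO$ determines $\OO$. So $Z$ has only one open orbit,
that is, $Z=\overline{\OO}$. As $E_\OO$ lies in the family of $\cJ$, the orbit determines
$\cJ$. Compatibility with the orders is Lemma~\ref{lempos}\eqref{lempos.1}.
\end{proof}

For $E$ in the family of $\cJ$, set $\OO^\ell(E):=\OO(\cJ)$. Then
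\begin{equation}\label{eqIZ}
I_Z=\bigoplus_{\OO^\ell(E)\subset Z}\CW_E .
\end{equation}
By Theorem~\ref{thmcell}, an orbit $\OO$ is attached to a cell if and only if
$\OO^\ell(E_\OO)=\OO$.

\subsection{Arbitrary perverse sheaves}\label{s4.2}

The next argument is a sheaf theoretic analogue of passing from a simple module to
the Harish-Chandra bimodule of its locally finite endomorphisms.

\begin{theorem}\label{thmwf}
For any simple perverse sheaf $F$ on $\cB$, there is a two-sided cell $\cJ$ such that
$\WF(F)=\overline{\OO(\cJ)}$.
\end{theorem}

\begin{proof}
Set $X=\cB\times\cB$. For a complex $K$ on $X$, set $F\circ K:=p_{2*}(p_1^*F\otimes K)$.
This functor of $K$ has the right adjoint $F'\mapsto\mathbb{D}F\boxtimes F'$, where
$\mathbb{D}$ is Verdier duality. It sends the constant sheaf $\delta$ of the diagonal to $F$.
So, with $K_0:=\mathbb{D}F\boxtimes F$, there is a morphism $\eta:\delta\to K_0$ such that
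$F\circ\eta$ is a split monomorphism.

Let $\alpha,\pi:G\times X\to X$ be the action and the projection, and set
$K:=\pi_*\alpha^*K_0$. Restriction to $\{1\}\times X$ gives a morphism $K\to K_0$. As
$\alpha^*\delta\cong\pi^*\delta$, the morphism $\eta$ factors through it. Hence $F$ is a
direct summand of $F\circ K$.

The complex $K$ is $G$-equivariant and the orbits $Y_w$ are simply connected. Thus all
composition factors of the perverse cohomology of $K$ are of the form $\bIC_w$. Since $F$ is
simple, it is a composition factor of the perverse cohomology of $F\circ\bIC_w$ for one of
these $w$. By (M2) and (M4), we get $\WF(F)\subset\WF(\IC_w)$.

Conversely, $\Lambda:=\mu_2^{-1}(\WF(F))\subset T^*X$ is closed, conic and $G$-stable, and it
contains $\Sing(K_0)$. Hence $\Sing(\alpha^*K_0)\subset T^*G\times\Lambda$, and (M4) gives
$\Sing(K)\subset\Lambda$. By (M2), we get $\WF(\IC_w)\subset\WF(F)$. It remains to apply
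Theorem~\ref{thmcell}.
\end{proof}

\section{Two bounds for the orbit of a family}\label{s5}

\subsection{Fixed points of $\ell'$-elements}\label{s5.1}

Let $g$ be an automorphism of finite order of a smooth variety $Y$. We identify $T^*(Y^g)$
with $(T^*Y)^g$. The following lemma is a simple microlocal Lefschetz formula,
compare with \cite{MT}.

\begin{lemma}\label{lemfix}
Assume that the order of $g$ is prime to $\ell$. Let $F$ be a $\langle g\rangle$-equivariant
complex on $Y$ such that $g$ acts trivially on the cohomology of the stalks at all points of
$Y^g$. Then the characteristic cycle of $\tau:=\chi(F)|_{Y^g}$ is supported in $\Sing(F)$.
\end{lemma}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed. Suppose that a component of $\CC(\tau)$ is
not contained in $\Sing(F)$. Choose a general point $(y,\xi)\notin\Sing(F)$ on it, and a germ
$f_0$ on $Y^g$ as in (M1). Linearize $g$ near $y$ and compose $f_0$ with the invariant
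projection onto $Y^g$. This gives a $g$-invariant germ $f$ on $Y$ with $df(y)=\xi$. Let $M$ be
its Milnor fibre in a small invariant closed ball. Then $M^g$ is the Milnor fibre of $f_0$.

By (M3), we have an equivariant isomorphism $F_y\cong R\Gamma(M,F)$. We compare the alternating
sums of the Brauer characters at $g$. They are defined, and additive in exact sequences, because
the order of $g$ is prime to $\ell$. On the left we get $\tau(y)$.

On the right, choose an invariant triangulation of $M$ such that the cohomology of $F$ is constant
on open simplices, and such that each simplex which is stable under $g$ is fixed pointwise. Filter
$R\Gamma(M,F)$ by skeleta. An orbit of more than one simplex contributes modules induced from a
proper subgroup of $\langle g\rangle$, and their Brauer characters vanish at $g$. The fixed
simplices contribute $\int_{M^g}\tau\,d\chi$. By (M1), the multiplicity of our component is zero,
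a contradiction.
\end{proof}

\begin{proposition}\label{proplow}
Let $g\in T$ be an $\ell'$-element, $E\in\Irr(W)$ and $E'$ a constituent of $E|_{W_g}$. Then the
nilpotent $G_g$-orbit $\OO_{E'}$ is contained in the closure of $\OO^\ell(E)$. In particular,
$\OO_E\leq\OO^\ell(E)$.
\end{proposition}

\begin{proof}
Set $Z=\overline{\OO^\ell(E)}$. The flag variety $\cB'=G_gB/B$ of $G_g$ is a connected component
of $\cB^g$, and its moment map is the restriction of $\mu$. For $w\in W_g$, the $G_g$-orbit in
$\cB'\times\cB'$ indexed by $w$ is contained in $Y_w$. The sign character of $W$ restricts to that
of $W_g$. So, up to a global sign, restriction of functions to $\cB'\times\cB'$ is the linear map
$\mathrm{res}:\CW\to\mathbb{C}[W_g]$ which deletes all terms outside $W_g$.

Stabilizers in $G$ of points of $\cB\times\cB$ are connected, so they act trivially on the
cohomology of the stalks of $\bIC_w$. Thus Lemma~\ref{lemfix} applies to $\bIC_w$. It shows that
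the cycle of any element of $\mathrm{res}(I_Z)$ is supported over $Z\cap\mathrm{Lie}(G_g)$.

By \eqref{eqIZ}, the ideal $I_Z$ contains $c=\sum_{w\in W}\mathrm{tr}(w^{-1},E)\,w$. The element
$\mathrm{res}(c)$ acts on $E'$ by a non-zero scalar. Now (S1), applied to $G_g$, gives
$\OO_{E'}\subset Z$.
\end{proof}

\subsection{Local systems of $\ell$-power order}\label{s5.2}

Let $s\in T^\vee$. We view $W(s)$ as a Coxeter group, using the positive roots of $B$. Let $P_{y,w}$
be its Kazhdan-Lusztig polynomials. For $w\in W(s)$, set
\begin{displaymath}
c_w:=\sum_{y\in W(s)}\sgn(yw)P_{y,w}(1)\,y\in\mathbb{Z}[W(s)]\subset\CW .
\end{displaymath}

\begin{lemma}\label{lemeff}
If $s$ is an $\ell$-element, then each $c_w$ is effective.
\end{lemma}

\begin{proof}
Let $U$ be the unipotent radical of $B$. Let $R$ be the ring of integers of a finite extension of
$\mathbb{Q}_\ell$ which contains the values of $s$. We may take for $\Bbbk$ the residue field of $R$.
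The fundamental group of $BwB/U$ is $X_*(T)$, so $s$ defines a local system of free $R$-modules of
rank one on $BwB/U$. Let $F$ be its intersection cohomology complex on $G/U$.

By \cite[Theorem~1.24]{Lu1}, see also \cite{LY}, the stalks of $F\otimes\mathbb{Q}$ on $ByB/U$ vanish
unless $y\in W(s)$. In the latter case their Euler characteristic is $(-1)^{|w|+\dim T}P_{y,w}(1)$.

The perverse sheaf $F$ is torsion free. So $F\otimes_R^L\Bbbk$ is perverse, see \cite{Ju}, and it has
the same Euler characteristics as $F\otimes\mathbb{Q}$. The monodromy along the fibres of $G/U\to\cB$
acts on $F$ through $s$. It acts trivially on $F\otimes_R^L\Bbbk$, since $\Bbbk$ has no non-trivial
roots of unity of $\ell$-power order. Hence each composition factor of $F\otimes_R^L\Bbbk$ is the
inverse image of some $\IC_y$, shifted by $\dim T$. Taking Euler characteristics proves the claim.
\end{proof}

\begin{proposition}\label{propup}
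Let $s\in T^\vee$ be an $\ell$-element, $E\in\Irr(W)$ and $E'$ a constituent of $E|_{W(s)}$. Then
$d(\OO^\ell(E))\geq\mathbf{a}(E')$.
\end{proposition}

\begin{proof}
Set $m=\mathbf{a}(E')$. Let $I'$ be the sum of the blocks of all $E''\in\Irr(W(s))$ with
$\mathbf{a}(E'')\geq m$. This is a sum of Kazhdan-Lusztig cell ideals, see \cite[Chapter~5]{Lu1}, so
it is spanned by some of the $c_w$. Take such a $c_w$. Among the orbits attached to the $[L_x]$
occurring in $c_w$, let $\OO$ have the largest dimension.

By Lemmata~\ref{lemeff} and~\ref{lempos}\eqref{lempos.2}, $c_w$ does not annihilate $E_\OO$. So
$E_\OO|_{W(s)}$ has a constituent $E''$ with $\mathbf{a}(E'')\geq m$. By \eqref{eqb}, we have
\begin{displaymath}
d(\OO)=\mathbf{b}(E_\OO)\geq\mathbf{b}(E'')\geq\mathbf{a}(E'')\geq m .
\end{displaymath}
Therefore $I'\subset I_Z$, where $Z$ is the union of all orbits with $d\geq m$. As $I'$ does not
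annihilate $E$, formula~\eqref{eqIZ} gives $\OO^\ell(E)\subset Z$.
\end{proof}

\section{Classification of families and special modules}\label{s6}

\subsection{Two results on character sheaves}\label{s6.1}

The two theorems quoted here concern coefficients of characteristic zero and do not involve $\ell$.
Both rely on case-by-case analysis.

For $E\in\Irr(W)$, let $\OO^0(E)$ be the special orbit whose Springer representation lies in Lusztig's
family of $E$. We have $d(\OO^0(E))=\mathbf{a}(E)$. Let $K_E$ be the simple summand of the
Grothendieck-Springer sheaf on $G$ indexed by $E$. For $g\in T$ and a unipotent $u\in G_g$, the stalk
of $K_E$ at $gu$ is, up to shift,
\begin{equation}\label{eqstalk}
\mathrm{Hom}_{W_g}\big(E,H^*(\cB'_u)\big),
\end{equation}
where $\cB'_u$ is the Springer fibre of $u$ for $G_g$, see \cite[Section~8]{Lu2}. Each constituent $E'$
of $H^*(\cB'_u)$ satisfies $u\in\overline{\OO_{E'}}$.

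Fix $u\in\OO^0(E)$, and let $\overline{A}$ be Lusztig's canonical quotient of the component group of
$Z_G(u)$. It is an elementary abelian $2$-group, or one of $S_3$, $S_4$ and $S_5$. The group $S_5$ occurs
only for the orbit $E_8(a_7)$.

\begin{theorem}[{\cite[Theorem~2.4]{Lu4}}]\label{thmlu}
There are a conjugacy class $\gamma(E)$ in $\overline{A}$ and an irreducible representation $\sigma(E)$
of its centralizer with the following property. For a semi-simple $g\in Z_G(u)$, the stalk of $K_E$ at
$gu$ is non-zero if and only if the image of $g$ lies in $\gamma(E)$. In that case $Z_G(gu)$ acts on
the stalk via $\sigma(E)$. The pair $(\gamma(E),\sigma(E))$ determines $E$ inside Lusztig's family.
\end{theorem}

We denote by $n(E)\in\{1,2,\dots,6\}$ the order of the elements in $\gamma(E)$.

\begin{theorem}[{\cite[Sections~2 and~3]{GH}, see also \cite{Lu3}}]\label{thmgh}
For each orbit $\OO$, there are an element $s\in T^\vee$ of finite order and a Lusztig family
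$\mathcal{F}$ of $W(s)$ with the following properties.
\begin{enumerate}[$($i$)$]
\item The truncated induction of the special member of $\mathcal{F}$ is $E_\OO$.
\item The finite group attached to $\mathcal{F}$ has the same order as the component group of $\OO$.
\item If $\OO_E=\OO$, then $E|_{W(s)}$ contains a member of $\mathcal{F}$.
\end{enumerate}
\end{theorem}

In \cite{GH}, the last property is stated for sheaves: every irreducible equivariant local system on
$\OO$ is the restriction of a character sheaf attached to $(s,\mathcal{F})$. For local systems in the
ordinary Springer correspondence, this is the statement above.

\subsection{Centralizers of elements of prime power order}\label{s6.2}

Let $\Phi$ be the system of roots, or of coroots, of $G$. Up to conjugacy, the subsystems
$\Psi\subset\Phi$ on which an element of $\mathrm{Hom}(\mathbb{Z}\Phi,\mathbb{C}^\times)$ is trivial are
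exactly those generated by proper subsets of the extended Dynkin diagram. The torsion subgroup of
$\mathbb{Z}\Phi/\mathbb{Z}\Psi$ has order $m(\Psi)$, the greatest common divisor of the marks of the
omitted nodes, see \cite{So1}. Hence $m(\Psi)$ is a prime power, with one exception: for
$\Psi_6:=A_5+A_2+A_1$ in $E_8$ we have $m(\Psi_6)=6$.

If $m(\Psi)$ is a power of a prime $r$, then $\Psi$ is the subsystem of an $r$-element. Indeed, the
elements with subsystem $\Psi$ form a non-empty open subset of
$\mathrm{Hom}(\mathbb{Z}\Phi/\mathbb{Z}\Psi,\mathbb{C}^\times)$. The component group of this
diagonalizable group is an $r$-group, so its $r$-elements are dense. If $\Phi$ is the system of coroots,
such an element extends to an $r$-element of $T^\vee$.

In type $E_8$, let $E_\star$ be the truncated induction of the sign representation of $W(\Psi_6)$. It is
the Springer representation $\phi_{2016,19}$ of the orbit $A_5+A_1$, and $\OO^0(E_\star)=E_8(a_7)$. For
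such data we refer to \cite[Chapter~13]{Ca} and \cite{So2}.

\begin{lemma}\label{lemr}
If $E\neq E_\star$, then there are a prime $r$, an $r$-element $s\in T^\vee$ and a constituent $E'$ of
$E|_{W(s)}$ such that $\mathbf{a}(E')=d(\OO_E)$.
\end{lemma}

\begin{proof}
Theorem~\ref{thmgh} gives $s$ and $E'$ with $\mathbf{a}(E')=d(\OO_E)$. By the above, we may replace $s$
by an element of prime power order, unless its subsystem is $\Psi_6$.

In the latter case $W(s)$ is a product of symmetric groups. So $\mathcal{F}=\{E'\}$, the component group
of $\OO_E$ is trivial, and $E=j(E')$. Further, $E'$ is the truncated induction of the sign representation
of a parabolic subgroup $W'$ of $W(s)$, and $W'$ is proper since $E\neq E_\star$. The subsystem of $W'$
has $m\in\{1,2,3\}$, so $W'=W(s')$ for an element $s'$ of prime power order. The sign representation of
$W'$ occurs in $E$, and its $\mathbf{a}$-invariant is $\mathbf{a}(E')$.
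\end{proof}

\begin{lemma}\label{lemsix}
The module $E_\star$ contains the trivial representation of $W(\Psi_6)$. Moreover, $n(E)=6$ if and only
if $E=E_\star$.
\end{lemma}

\begin{proof}
The group $W(E_8)$ has only one irreducible representation of dimension $2016$. Hence
$E_\star\otimes\sgn\cong E_\star$, which gives the first claim.

If $n(E)=6$, then $\OO^0(E)=E_8(a_7)$. An element $u$ of this orbit is distinguished, and the reductive
part of $Z_G(u)$ is $S_5$. Let $g\in S_5$ have order six. The element $u$ is distinguished in $G_g$, and
$G_g$ is semi-simple. Thus $G_g$ has type $\Psi_6$ and $u$ is regular in it. By \eqref{eqstalk} and the
first claim, $K_{E_\star}$ has a non-zero stalk at $gu$. So $n(E_\star)=6$.

The variety $\cB^{gu}$ is finite. The group $Z_G(gu)$ is the product of the centre of $G_g$ and a
connected group, so it acts trivially on $\cB^{gu}$. Hence $\sigma(E)$ is trivial whenever $n(E)=6$.
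As $S_5$ has one class of elements of order six, Theorem~\ref{thmlu} gives $E=E_\star$.
\end{proof}

\subsection{Families}\label{s6.3}

\begin{theorem}\label{thmfam}
Let $E\in\Irr(W)$.
\begin{enumerate}[$($i$)$]
\item\label{thmfam.1} If $\ell$ does not divide $n(E)$, then $\OO^\ell(E)=\OO^0(E)$.
\item\label{thmfam.2} If $n(E)$ is a power of $\ell$, then $\OO^\ell(E)=\OO_E$.
\item\label{thmfam.3} In the remaining case, $E=E_\star$ and $\ell\in\{2,3\}$. We have
$\OO^2(E_\star)=E_7(a_5)$ and $\OO^3(E_\star)=E_6(a_3)+A_1$.
\end{enumerate}
Moreover, $\OO_E=\OO^0(E)$ if and only if $n(E)=1$.
\end{theorem}

\begin{proof}
Fix $u\in\OO^0(E)$ and assume that $\ell\nmid n(E)$. Each component of $Z_G(u)$ contains an element of
finite order. Passing to its $\ell'$-part, we find an $\ell'$-element $g\in Z_G(u)$ with image in
$\gamma(E)$. After conjugation, $g\in T$. By Theorem~\ref{thmlu} and \eqref{eqstalk}, the module $E|_{W_g}$
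has a constituent $E'$ with $u\in\overline{\OO_{E'}}$. Proposition~\ref{proplow} gives
$\OO^0(E)\leq\OO^\ell(E)$. Proposition~\ref{propup}, with $s=1$, gives $d(\OO^\ell(E))\geq d(\OO^0(E))$.
This proves claim~\eqref{thmfam.1}.

If $n(E)=1$, we can take $g=1$, and then $\OO^0(E)\leq\OO_E\leq\OO^\ell(E)=\OO^0(E)$. If $n(E)>1$, then
$K_E$ vanishes on $\OO^0(E)$. It does not vanish on $\OO_E$, so $\OO_E\neq\OO^0(E)$. This proves the last
assertion, and claim~\eqref{thmfam.2} for $n(E)=1$.

Let $n(E)>1$ be a power of $\ell$. By Lemma~\ref{lemsix}, we have $E\neq E_\star$, so we can take $r$ as in
Lemma~\ref{lemr}. Propositions~\ref{proplow} and~\ref{propup}, applied in characteristic $r$, give
$\OO^r(E)=\OO_E$. As $\OO_E\neq\OO^0(E)$, claim~\eqref{thmfam.1} in characteristic $r$ shows that $r$
divides $n(E)$. Hence $r=\ell$, proving claim~\eqref{thmfam.2}.

In the remaining case $n(E)=6$, so $E=E_\star$. The system $\Psi_6$ has parabolic subsystems $A_5+A_2$ and
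$A_5+2A_1$, with $m=3$ and $m=2$, respectively. Their regular nilpotent elements lie in $E_7(a_5)$ and in
$E_6(a_3)+A_1$, see \cite{So1}. These orbits have $d=17$ and $d=18$. By Lemma~\ref{lemsix}, $E_\star$
contains the trivial representations of both Weyl groups. So Proposition~\ref{proplow} gives
\begin{displaymath}
\OO^2(E_\star)\geq E_7(a_5)\qquad\text{and}\qquad\OO^3(E_\star)\geq E_6(a_3)+A_1 .
\end{displaymath}

Now let $s\in T^\vee$ be an element of order six with subsystem $\Psi_6$. Then $W(s^3)$ has type $E_7+A_1$
and $W(s^2)$ has type $E_6+A_2$. By transitivity of truncated induction, the restrictions of $E_\star$ to
these groups contain $\phi_{70,18}\boxtimes\sgn$ and $\phi_{15,16}\boxtimes\sgn$, respectively. The
$\mathbf{a}$-invariants of these modules are $16+1=17$ and $15+3=18$. By Proposition~\ref{propup}, both
inequalities above are equalities.
\end{proof}

\subsection{Special modules}\label{s6.4}

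\begin{theorem}\label{thmclass}
For a nilpotent orbit $\OO$, the following conditions are equivalent.
\begin{enumerate}[$($a$)$]
\item\label{cl.a} $\overline{\OO}$ is the wave front set of a simple perverse sheaf on $\cB$.
\item\label{cl.b} $\OO=\OO(\cJ)$ for some two-sided cell $\cJ$.
\item\label{cl.c} $n(E_\OO)$ is a power of $\ell$.
\item\label{cl.d} $\OO$ is $\ell$-special.
\end{enumerate}
Consequently, two-sided cells are in bijection with $\ell$-special orbits. The cell of $\OO$ has special
module $E_\OO$ and consists of $\dim E_\OO$ left cells.
\end{theorem}

\begin{proof}
Conditions \eqref{cl.a} and \eqref{cl.b} are equivalent by Theorems~\ref{thmcell} and~\ref{thmwf}.
Condition~\eqref{cl.b} says that $\OO^\ell(E_\OO)=\OO$. By Theorem~\ref{thmfam}, this is equivalent
to~\eqref{cl.c}.

Assume~\eqref{cl.d}, with $E_\OO=j(E')$. Then $\mathbf{a}(E')=\mathbf{b}(E')=d(\OO)$.
Propositions~\ref{proplow} and~\ref{propup} give $\OO^\ell(E_\OO)=\OO$, which is~\eqref{cl.b}.

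Assume~\eqref{cl.c}. If $n(E_\OO)=1$, then $\OO$ is special and we take $s=1$. Otherwise, the proof of
Theorem~\ref{thmfam}\eqref{thmfam.2} gives an $\ell$-element $s$ and a constituent $E'$ of $E_\OO|_{W(s)}$
with $\mathbf{a}(E')=d(\OO)$. By \eqref{eqb}, we have
\begin{displaymath}
\mathbf{a}(E')\leq\mathbf{b}(E')\leq\mathbf{b}(E_\OO)=d(\OO)=\mathbf{a}(E').
\end{displaymath}
So $E'$ is special and $E_\OO=j(E')$, which is~\eqref{cl.d}. The last assertions follow from
Theorem~\ref{thmcell} and Subsection~\ref{s2.3}.
\end{proof}

\section{Two-sided cells: explicit description and examples}\label{s7}

\subsection{Cells as subsets of $W$}\label{s7.1}

Theorem~\ref{thmfam} and formula~\eqref{eqIZ} describe all ideals $I_Z$ in terms of the characters of $W$.
The cells are then obtained by Gaussian elimination.

\begin{corollary}\label{corlead}
Let $w\in W$ and let $Z\subset\cN$ be closed and $G$-stable. Then $\WF(\IC_w)\subset Z$ if and only if
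$\bigoplus_{\OO^\ell(E)\subset Z}\CW_E$ contains an element of the form $w+\sum_{y<w}n_yy$. Two elements
$x$ and $y$ lie in the same two-sided cell if and only if $\WF(\IC_{xw_0})=\WF(\IC_{yw_0})$.
\end{corollary}

\begin{proof}
The class $[\IC_w]$ has the given form, and it occurs with coefficient one in any element of this form.
Now use \eqref{eqIZ}. The second claim is contained in Theorem~\ref{thmcell}.
\end{proof}

If $\ell$ is good, then it divides no $n(E)$, and the answer is the same as in characteristic zero.
We now turn to bad primes.

\subsection{Classical types}\label{s7.2}

\begin{corollary}\label{corclassical}
Let $G$ be of type $B$, $C$ or $D$, and let $\ell=2$. Then $\WF(\IC_w)=\overline{\St(w)}$ for all $w\in W$.
In particular, every nilpotent orbit occurs, and all Springer representations $E_\OO$ are special modules.
\end{corollary}

\begin{proof}
Here $n(E)\in\{1,2\}$ for all $E$, so $I_Z=S_Z$ by Theorem~\ref{thmfam}. The element of $\CW$ with cycle
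$[\Lambda_w]$ is $w$ plus lower terms, and it lies in $S_Z$ for $Z=\overline{\St(w)}$. By
Corollary~\ref{corlead}, we get $\WF(\IC_w)\subset Z$. The opposite inclusion holds since
$\Lambda_w\subset\Sing(\bIC_w)$.
\end{proof}

This gives a sufficient condition for torsion. If $\St(w)$ is not special, then some stalk or costalk of
the integral intersection cohomology complex of $\overline{BwB/B}$ has $2$-torsion. Indeed, otherwise the
complexes over $\mathbb{Q}$ and over $\mathbb{F}_2$ would have the same class, and hence the same wave
front set. Over $\mathbb{Q}$, however, the wave front set is the closure of a special orbit. The first
example is the singular Schubert divisor in type $B_2$, for which $\St(w)$ is the minimal orbit.

\subsection{Exceptional types}\label{s7.3}

By Theorem~\ref{thmclass}, a non-special orbit is $\ell$-special for exactly one prime $\ell$, except that
$A_5+A_1$ in $E_8$ is $\ell$-special for none. The relevant truncated inductions can be read off from the
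tables in \cite{So2}. The only non-special $5$-special orbit is $A_4+A_3$ in $E_8$. The non-special
$3$-special orbits are listed below, and all remaining non-special orbits are $2$-special. The last four
columns give the numbers of two-sided cells.
\begin{displaymath}
\begin{array}{c|l|cccc}
 & \text{non-special $3$-special orbits} & \ell=2 & \ell=3 & \ell=5 & \ell>5\\ \hline
G_2 & A_1 & 4 & 4 & 3 & 3\\
F_4 & \widetilde{A}_2+A_1 & 15 & 12 & 11 & 11\\
E_6 & 2A_2+A_1 & 20 & 18 & 17 & 17\\
E_7 & 2A_2+A_1,\ \ A_5+A_1 & 43 & 37 & 35 & 35\\
E_8 & 2A_2+A_1,\ \ 2A_2+2A_1, & 64 & 50 & 47 & 46\\
    & E_6(a_3)+A_1,\ \ E_6+A_1 & & & &
\end{array}
\end{displaymath}

Two questions remain open. We have not decided whether the inverse of the bijection $\cJ\mapsto\OO(\cJ)$
also preserves the orders. Further, for bad $\ell$ we have determined the number of left cells in each
two-sided cell, but not the left cells themselves.

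\begin{thebibliography}{99999}
\bibitem[AR]{AR} P.~Achar, S.~Riche. Modular perverse sheaves on flag varieties I: tilting and parity
sheaves. Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 49} (2016), 325--370.
\bibitem[BV1]{BV1} D.~Barbasch, D.~Vogan. Primitive ideals and orbital integrals in complex classical
groups. Math. Ann. {\bf 259} (1982), 153--199.
\bibitem[BV2]{BV2} D.~Barbasch, D.~Vogan. Primitive ideals and orbital integrals in complex exceptional
groups. J. Algebra {\bf 80} (1983), 350--382.
\bibitem[BBM]{BBM} A.~Beilinson, R.~Bezrukavnikov, I.~Mirkovi\'c. Tilting exercises.
Mosc. Math. J. {\bf 4} (2004), 547--557.
\bibitem[BR]{BR} R.~Bezrukavnikov, S.~Riche. A topological approach to Soergel theory. arXiv:1807.07614.
\bibitem[BB]{BB} W.~Borho, J.-L.~Brylinski. Differential operators on homogeneous spaces III.
Invent. Math. {\bf 80} (1985), 1--68.
\bibitem[BDT]{BDT} O.~Brunat, O.~Dudas, J.~Taylor. Unitriangular shape of decomposition matrices of
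unipotent blocks. Ann. of Math. (2) {\bf 192} (2020), 583--663.
\bibitem[Ca]{Ca} R.~Carter. Finite groups of Lie type. Wiley, 1985.
\bibitem[Ch]{Ch} R.~Chaneb. Basic sets for unipotent blocks of finite reductive groups in bad
characteristic. Int. Math. Res. Not. (2021).
\bibitem[CG]{CG} N.~Chriss, V.~Ginzburg. Representation theory and complex geometry. Birkh\"auser, 1997.
\bibitem[GH]{GH} M.~Geck, D.~H\'ezard. On the unipotent support of character sheaves.
Osaka J. Math. {\bf 45} (2008), 819--831.
\bibitem[GS]{GS} S.~Guillermou, P.~Schapira. Microlocal theory of sheaves and Tamarkin's non
displaceability theorem. In: Homological mirror symmetry and tropical geometry, 43--85, Springer, 2014.
\bibitem[Je1]{Je1} L.~T.~Jensen. The ABC of $p$-cells. arXiv:1901.02323.
\bibitem[Je2]{Je2} L.~T.~Jensen. Cellularity of the $p$-canonical basis for symmetric groups.
arXiv:2009.11715.
\bibitem[Jo]{Jo} A.~Joseph. On the associated variety of a primitive ideal.
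J. Algebra {\bf 93} (1985), 509--523.
\bibitem[Ju]{Ju} D.~Juteau. Decomposition numbers for perverse sheaves.
Ann. Inst. Fourier {\bf 59} (2009), 1177--1229.
\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira. Sheaves on manifolds. Springer, 1990.
\bibitem[KT]{KT} M.~Kashiwara, T.~Tanisaki. The characteristic cycles of holonomic systems on a flag
manifold related to the Weyl group algebra. Invent. Math. {\bf 77} (1984), 185--198.
\bibitem[KM]{KM} T.~Kildetoft, V.~Mazorchuk. Special modules over positively based algebras.
arXiv:1601.06975.
\bibitem[Lu1]{Lu1} G.~Lusztig. Characters of reductive groups over a finite field.
Annals of Mathematics Studies {\bf 107}, Princeton University Press, 1984.
\bibitem[Lu2]{Lu2} G.~Lusztig. Character sheaves II. Adv. Math. {\bf 57} (1985), 226--265.
\bibitem[Lu3]{Lu3} G.~Lusztig. Unipotent classes and special Weyl group representations.
J. Algebra {\bf 321} (2009), 3418--3449.
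\bibitem[Lu4]{Lu4} G.~Lusztig. Restriction of a character sheaf to conjugacy classes.
Bull. Math. Soc. Sci. Math. Roumanie {\bf 58} (2015), 297--309. arXiv:1204.3521.
\bibitem[LY]{LY} G.~Lusztig, Z.~Yun. Endoscopy for Hecke categories, character sheaves and
representations. Forum Math. Pi {\bf 8} (2020), e12.
\bibitem[MT]{MT} Y.~Matsui, K.~Takeuchi. Microlocal study of Lefschetz fixed-point formulas for
higher-dimensional fixed point sets. Int. Math. Res. Not. (2010), 882--913.
\bibitem[MRT]{MRT} V.~Miemietz, M.~Roth, D.~Tubbenhauer. The subregular and submaximal $p$-cells.
arXiv:2608.19798.
\bibitem[So1]{So1} E.~Sommers. A generalization of the Bala-Carter theorem for nilpotent orbits.
Int. Math. Res. Not. (1998), 539--562.
\bibitem[So2]{So2} E.~Sommers. Lusztig's canonical quotient and generalized duality.
J. Algebra {\bf 243} (2001), 790--812.
\bibitem[VW]{VW} K.~Vilonen, G.~Williamson. Characteristic cycles and decomposition numbers.
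Math. Res. Lett. {\bf 20} (2013), 359--366.
\bibitem[Wi]{Wi} G.~Williamson. On torsion in the intersection cohomology of Schubert varieties.
arXiv:1512.08295.
\end{thebibliography}

\end{document}
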